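\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}

\title{Long time dynamics for Klein-Gordon systems with a conserved charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider undamped, Poincar\'e and phase invariant nonlinear Klein-Gordon equations for a field with values in $\C^N$, $N\ge2$, in dimensions $3\le d\le5$. For a generic smooth nonlinearity, we prove that every radial solution which is bounded in the energy space is asymptotically the sum of a free wave and a modulated solitary wave $e^{i\omega t}\varphi(x)$. There is no smallness assumption and no spectral assumption. The error tends to zero in the energy norm if $d=5$, and in the energy norm away from zero frequency if $d=3,4$. The main step is a rigidity theorem: for a generic nonlinearity, solitary waves are the only radial solutions that do not radiate.
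\end{abstract}

\maketitle

\section{Introduction}

A bounded solution of a nonlinear dispersive equation is expected to split, for large times, into solitary waves and a free wave. Among non-integrable equations, this \emph{soliton resolution} is best understood for energy critical waves, following Duyckaerts, Kenig and Merle \cite{DKM}; see also \cite{JL}. The exterior energy estimates of \cite{DKM} fail for Klein-Gordon waves, which are slower than light. For subcritical Klein-Gordon equations, Nakanishi and Schlag \cite{NS} described the dynamics slightly above the ground state energy. Burq, Raugel and Schlag \cite{BRS1} obtained the radial resolution at all energies after adding a damping term, which they later allowed to decay in time \cite{BRS2}. C\^ote, Martel and Yuan \cite{CMY} removed the symmetry in one dimension. Damping provides a Lyapunov functional, and it also destroys all time-periodic solitary waves. The undamped problem is described as widely open in the recent paper \cite{Ish}.

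Here we treat Hamiltonian equations in which time-periodic solitary waves are present. Let $N\ge2$ and $3\le d\le5$. For $u:\R\times\R^d\to\C^N$, consider
\begin{equation}\label{KG}
\p_t^2u-\Delta u+u-\nabla F(u)=0,\qquad \vec u=(u,\p_tu)\in\calH=H^1_{rad}\times L^2_{rad},
\end{equation}
where $F$ is real valued and \emph{invariant}, meaning that $F(e^{i\theta}u)=F(u)$ for $\theta\in\R$. The energy and the charge
\[
E(\vec u)=\frac12\|\vec u\|_{\calH}^2-\int F(u)\,dx,\qquad Q(\vec u)=\operatorname{Im}\int\sum_{j}\bar u_j\,\p_tu_j\,dx
\]
are conserved. A \emph{solitary wave} is a solution $e^{i\omega t}\varphi(x)$ with $\omega\in\R$ and $\varphi\in H^1_{rad}$. We denote by $\calS\subset\calH$ the set of their data $(\varphi,i\omega\varphi)$, zero included. Such waves, also called Q-balls, can be stable \cite{Col,Sha}. A \emph{free wave} is a solution of \eqref{KG} with $F=0$.

Let $\calE$ be the Fr\'echet space of smooth invariant functions $h:\C^N\to\R$ which are bounded with all their derivatives and are $O(|u|^4)$ at the origin. A property is \emph{generic} if it holds outside a meagre set, and hence on a dense set. We first state the result for a model case.

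\begin{theorem}\label{th:special}
Let $d=5$ and $F(u)=\frac{|u|^4}{4(1+|u|^2)}+h(u)$. For generic $h$ in a neighborhood of $0$ in $\calE$, every solution of \eqref{KG} is global, and there exist a free wave $u_L$ and a compact connected set $\Omega\subset\calS$ such that
\[
\operatorname{dist}_{\calH}\big(\vec u(t)-\vec u_L(t),\Omega\big)\to0\qquad\text{as }t\to+\infty.
\]
On the nonempty open set of data with $E<|Q|$, the set $\Omega$ consists of nonzero solitary waves with $\omega\neq0$.
\end{theorem}

More generally, we fix a function $F_*$ satisfying the following hypotheses.
\begin{itemize}
\item[(H.1)] $F_*$ is smooth and invariant, and $F_*(u)=O(|u|^4)$ as $u\to0$.
\item[(H.2)] The derivative $D^kF_*$ is bounded for each $k\ge4$ if $d=3$, and for each $k\ge2$ if $d=4,5$.
\end{itemize}
We set $\calF=F_*+\calE$ and
\[
\|(w_0,w_1)\|_*=\|\nabla w_0\|_{L^2}+\|\nabla(1-\Delta)^{-1/2}w_1\|_{L^2}.
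\]
This is the energy norm with a weight that vanishes at zero frequency. On bounded subsets of $\calH$, convergence for $\|\cdot\|_*$ implies convergence in the local energy norms, and convergence of the first component in $L^r$ for $2<r\le\frac{2d}{d-2}$.

\begin{theorem}\label{th:main}
For generic $F\in\calF$, the following holds. If a solution of \eqref{KG} is bounded in $\calH$ for $t\ge0$, then there exist a free wave $u_L$ and a bounded set $\Omega\subset\calS$, compact and connected for $\|\cdot\|_*$, such that
\[
\inf_{\Phi\in\Omega}\|\vec u(t)-\vec u_L(t)-\Phi\|_*\to0\qquad\text{as }t\to+\infty.
\]
If $d=5$, the same is true with the norm of $\calH$, and all elements of $\Omega$ have energy $E(\vec u)-\frac12\|\vec u_L\|_{\calH}^2$ and charge $Q(\vec u)-Q(\vec u_L)$.
\end{theorem}

For focusing nonlinearities we obtain a Hamiltonian counterpart of the dichotomy in \cite{BRS1}.

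\begin{coro}\label{cor:cubic}
Let $d=3$ and $F=\frac14|u|^4+h$. For generic $h$ in a neighborhood of $0$ in $\calE$, a solution of \eqref{KG}
\begin{enumerate}
\item either blows up in finite positive time,
\item or is global and bounded for $t\ge0$ and decomposes as in Theorem~\ref{th:main}.
\end{enumerate}
\end{coro}

Some genericity is necessary. If $F$ depends only on $|u|$ and $e^{i\omega t}\varphi$ is a scalar solitary wave with real $\varphi\ne0$ and $\omega\neq0$, then $(\varphi\cos\omega t,\varphi\sin\omega t,0,\dots,0)$ is a periodic solution which stays away from $\calS$.

Our results fall short of the full conjecture in several respects. The solutions are radial, and nothing is claimed for an individual nonlinearity such as a pure power. The case $N=1$ is not covered, because the proof needs at least two independent invariant functions of $u$. We do not show that $\Omega$ is a single orbit of the phase rotation, although this follows whenever $d=5$ and the orbits of given energy and charge are isolated. Finally, for $d=3,4$ we do not exclude that the error retains some $L^2$ mass at vanishing frequency.

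\medskip

The limit points of a bounded solution are \emph{nonradiating}: they emit no free wave in either direction of time (see Section~\ref{sec:NR}). The core of the paper is their classification.

\begin{theorem}\label{th:rigid}
For generic $F\in\calF$, every nonradiating solution of \eqref{KG} is a solitary wave.
\end{theorem}

To prove it, we view a nonradiating solution $U$ as a map $q$ from the plane $(t,|x|)$ to the space of orbits $\C^N/U(1)$, and we add to $F$ a small, rapidly oscillating term. This has two effects. First, it creates high frequency waves on any light ray which is tangent to a level set of the phase of the oscillation. Where $q$ has rank two, such a wave can only be cancelled if $q$ takes the same value at a second point of the ray. Second, it creates a forced oscillation whose amplitude depends on the Minkowski metric. Comparing these amplitudes shows that two pieces of $U$ with the same image must be isometric. The two facts together force $q$ to have rank at most one. The second fact then yields an eikonal equation for $|U|$, from which we deduce that $|U|$ is independent of time.

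Let us relate this to earlier work. Attraction to solitary waves for generic equations with a symmetry group was conjectured by Komech; see \cite{KMV} for the relativistic version. With $U(1)$ symmetry it was proved by A.~I.~Komech and A.~A.~Komech for a nonlinearity concentrated at a point and for a mean field interaction \cite{KK1,KK2}. Their argument uses the Titchmarsh convolution theorem, and their models are not translation invariant. For radial Schr\"odinger equations, Tao \cite{T1,T2} reduced the problem to solutions with a compactness property, which remained to be classified. Section~\ref{sec:seq} follows his scheme, with an incoming/outgoing decomposition going back to Enss \cite{Enss}. The smoothness of limit solutions is in the spirit of \cite{HR}. That nonlinear interactions force radiation is the idea behind the perturbative results \cite{Sig,SW} and the nonexistence theorems for breathers \cite{Den,GGSZ}. For Baire arguments on the nonlinearity of a damped wave equation, see \cite{BR}. We know of no earlier large data resolution theorem for a translation invariant, non-integrable Hamiltonian equation with time-periodic solitary waves.

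\medskip

Section~\ref{sec:basic} contains the linear estimates and the regularity of nonradiating solutions. In Section~\ref{sec:proof} we prove Theorems~\ref{th:main} and~\ref{th:rigid}, using two generic properties which are established in Section~\ref{sec:generic}. Theorem~\ref{th:special} and Corollary~\ref{cor:cubic} are derived in Appendix~\ref{sec:app}.

\section{Basic properties}\label{sec:basic}

From now on we identify $\C^N$ with $\R^{2N}$, write $u\cdot v$ for the real scalar product, and denote the complex structure by $J$. The letter $i$ is reserved for Fourier analysis. We set $f=\nabla F$, $D=-i\nabla$ and $\LR{\xi}=(1+|\xi|^2)^{1/2}$.

\subsection{Local existence and linear estimates}

For $F\in\calF$ we have $|Df(u)|\les|u|^2$, and $Df$, $D^2f$ are bounded if $d\ge4$. Hence $f:H^1\to L^2$ is Lipschitz on bounded sets. The energy inequality then gives local well-posedness in $\calH$, with an existence time depending only on the norm of the data. In terms of $z=\LR{D}u-i\p_tu$, the equation reads
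\begin{equation}\label{eq:z}
\p_tz=i\LR{D}z-if(u),\qquad \|z\|_{L^2}=\|\vec u\|_{\calH}.
\end{equation}
Recall from \cite{Str} that radial functions satisfy
\begin{equation}\label{eq:radial}
|u(x)|\les|x|^{-1}\|u\|_{H^1},\qquad |x|\ge1.
\end{equation}
We also use two Strichartz estimates for the wave equation on unit time intervals:
\begin{equation}\label{eq:Strich}
\|v\|_{L^2_tL^r_x}\les\|\vec v(0)\|_{H^1\times L^2}+\|(\p_t^2-\Delta)v\|_{L^1_tL^2_x},
\end{equation}
with $r=\infty$ if $d=3$ and $v$ is radial \cite{KM}, and with $r=4$ if $d=5$ \cite{KT}. It follows that a solution with $\sup_t\|\vec u(t)\|_{\calH}\le K$ satisfies
\begin{equation}\label{eq:source}
\|\LR{x}^2f(u(t))\|_{L^2}+\int_t^{t+1}\|\LR{x}^2f(u(\tau))\|_{H^1}\,d\tau\le C_K.
\end{equation}
Indeed, on $|x|\ge1$ this follows from \eqref{eq:radial}. On $|x|\le1$ it follows from the boundedness of $Df$ if $d\ge4$, and from \eqref{eq:Strich} if $d=3$.

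For a radial function $\psi$ on $\R^d$, define the even function
\begin{equation}\label{eq:Abel}
\calR\psi(x)=\int_{\R^{d-1}}\psi(x,x')\,dx'=c\int_{|x|}^\infty\psi(r)(r^2-x^2)^{\frac{d-3}2}r\,dr,\qquad x\in\R.
\end{equation}
Its Fourier transform is the restriction of $\hat\psi$ to a line. Let $\zeta$ be a smooth cut-off with $\zeta=0$ on $(-\infty,\frac12]$ and $\zeta=1$ on $[1,\infty)$. For $0<\delta\le1$, put
\[
P_\delta=\zeta(|D|/\delta)\quad\text{on }\R^d,\qquad \Lambda_\delta=\zeta(-D/\delta)|D|^{\frac{d-1}2}\calR.
\]
Then $\Lambda_\delta$ intertwines the operators $\LR{D}$ of $\R^d$ and $\R$, and $\|\Lambda_\delta\psi\|_{H^m(\R)}=c\|P_\delta\psi\|_{H^m(\R^d)}$. On the range of $\Lambda_\delta$, the group $e^{it\LR{D}}$ propagates to the right.

\begin{lemma}\label{lem:prop}
Let $\chi$ be a smooth function on $\R$, bounded with all its derivatives. Assume that $t\ge0$ and $\operatorname{supp}\chi$ is bounded below, or that $t\le0$ and $\operatorname{supp}\chi$ is bounded above. Then for every integer $m\ge0$,
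\[
\|\chi e^{-it\LR{D}}\Lambda_\delta\psi\|_{H^m}\les\LR{t}^{-2}\|\LR{x}^2\psi\|_{H^m}.
\]
If $\psi$ is supported in a fixed ball and $|t|$ is large enough, the right-hand side may be replaced by $\LR{t}^{-2}\|\psi\|_{L^2}$.
\end{lemma}

\begin{proof}
It suffices to consider large positive $t$. By non-stationary phase, the kernel of $e^{-it\LR{D}}\zeta(-D/\delta)|D|^{(d-1)/2}$ is smooth on $\{x\ge-4ct\}$ for some $c=c(\delta)>0$. There, all its derivatives decay faster than any power of $t+|x|$. Split $\psi$ smoothly into parts supported in $|x|\le2ct$ and in $|x|\ge ct$. The transform $\calR$ of the first part is supported in $[-2ct,2ct]$, so it contributes $O(t^{-2}\|\psi\|_{L^2})$. The second part has $H^m$ norm $O(t^{-2}\|\LR{x}^2\psi\|_{H^m})$.
\end{proof}

We fix $\chi_\pm$ as in the lemma, with $\chi_++\chi_-=1$ and $\chi_\pm$ supported in $\{\pm x\ge-1\}$.

\subsection{Nonradiating solutions}\label{sec:NR}

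A solution $U$ of \eqref{KG} is \emph{nonradiating} if it is defined and bounded in $\calH$ for all $t\in\R$, and if $Z=\LR{D}U-i\p_tU$ satisfies
\[
e^{-it\LR{D}}Z(t)\rightharpoonup0\quad\text{weakly in $L^2$ as }t\to\pm\infty.
\]
Call $\psi$ a \emph{test function} if it is radial and $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$. Then $\|\LR{x}^{-2}e^{it\LR{D}}\psi\|_{L^2}\les\LR{t}^{-2}$. By \eqref{eq:z} and \eqref{eq:source}, any solution bounded by $K$ therefore satisfies
\begin{equation}\label{eq:cook}
\Big|\frac{d}{dt}\big\langle z(t_0+t),e^{it\LR{D}}\psi\big\rangle\Big|\le C_{K,\psi}\LR{t}^{-2}.
\end{equation}
So $U$ is nonradiating if and only if, for all test functions,
\begin{equation}\label{eq:NRquant}
|\langle Z(t),e^{it\LR{D}}\psi\rangle|\le C'_{K,\psi}\LR{t}^{-1},\qquad t\in\R.
\end{equation}

\begin{lemma}\label{lem:reg}
Let $s\ge3$ be an integer and $F=F_0+h$, where $F_0\in\calF$, and $h\in\calE$ is supported in a fixed compact subset of $\C^N\setminus\{0\}$ with $\|\nabla h\|_{C^s}\le C_0$. If $U$ is a nonradiating solution bounded by $K$ in $\calH$, then
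\[
\sup_t\Big(\|\vec U(t)\|_{H^{s+1}\times H^s}+\|\LR{x}^2\nabla F_0(U)\|_{H^{s+1}}+\|\nabla h(U)\|_{H^s}\Big)\le C.
\]
The constant depends only on $s$, $K$, $C_0$, the compact set, and bounds for finitely many seminorms of $F_0-F_*$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_1$. Duhamel's formula from $t=\pm\infty$ gives
\[
\chi_\pm\Lambda Z(t_0)=i\int_0^{\pm\infty}\chi_\pm e^{-it\LR{D}}\Lambda f(U(t_0+t))\,dt.
\]
By Lemma~\ref{lem:prop},
\begin{equation}\label{eq:boot}
\sup_t\|\vec U(t)\|_{H^{m+1}\times H^m}\les K+\sup_t\int_t^{t+1}\|\LR{x}^2f(U)\|_{H^m}\,d\tau.
\end{equation}
For $m=1$ the right-hand side is bounded by \eqref{eq:source}. Let $2\le m\le s$, and suppose that $U$ is bounded in $H^m$.

By \eqref{eq:radial}, the term $\nabla h(U)$ is supported in a fixed ball. Since $\nabla F_0(u)=O(|u|^3)$, a derivative of $\nabla F_0(U)$ of order at most $m$ is bounded on $|x|\ge1$ by products of at least three factors $\p^\alpha U$, of which at most one has order $m$. The others are $O(|x|^{-1})$ by \eqref{eq:radial}, which takes care of the weight.

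On a fixed ball, the Moser inequality applies as soon as $H^m\subset L^\infty$. This leaves the case $m=2$ with $d=4,5$. There we need $\nabla U\in L^2_tL^4_x$, which follows from the Sobolev inequality if $d=4$, and from \eqref{eq:Strich} applied to $\nabla U$ if $d=5$. Thus \eqref{eq:boot} is bounded for all $m\le s$. The same product estimates give the remaining two bounds.
\end{proof}

Taking $h=0$, we see that nonradiating solutions are smooth. We regard them as smooth functions $U(t,x)$ on $\R^2$ which are even in $x$. Let $\calZ_K\subset\calF\times C^\infty(\R^2)$ be the set of pairs $(F,U)$ such that $U$ is a nonradiating solution for $F$, bounded by $K$ in $\calH$. Lemma~\ref{lem:reg}, Ascoli's theorem and \eqref{eq:NRquant} give the following.

\begin{lemma}\label{lem:proper}
If $(F_n,U_n)\in\calZ_K$ and $F_n\to F$ in $\calF$, then a subsequence converges in $\calZ_K$. In particular, the projection to $\calF$ of a closed subset of $\calZ_K$ is closed.
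\end{lemma}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Convergence to a nonradiating solution along a subsequence}\label{sec:seq}

This step holds for every $F\in\calF$.

\begin{proposition}\label{prop:seq}
Let $u$ be bounded in $\calH$ for $t\ge0$. There is a free wave $u_L$ such that every sequence $t_n\to\infty$ has a subsequence along which
\[
\|\vec u(t_n)-\vec u_L(t_n)-\vec U(0)\|_*\to0
\]
for some nonradiating solution $U$. If $d=5$, the convergence holds in $\calH$.
\end{proposition}

\begin{proof}
By \eqref{eq:cook}, $e^{-it\LR{D}}z(t)$ has a weak limit $z_+$ as $t\to\infty$. Let $u_L$ be the free wave with $z_L(t)=e^{it\LR{D}}z_+$, and set $w=z-z_L$.

By weak compactness and Ascoli's theorem, we may assume that $z(t_n+t)\rightharpoonup Z(t)$ for every $t$, where $Z$ corresponds to a bounded solution $U$ on $\R$. Integrating \eqref{eq:cook} with $t_0=t_n$ gives
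\[
\big\langle z(t_n+t),e^{it\LR{D}}\psi\big\rangle=O(\LR{t}^{-1})+
\begin{cases}\langle z_L(t_n),\psi\rangle,&t\ge0,\\ \langle z(0),e^{-it_n\LR{D}}\psi\rangle,&-t_n\le t\le0.\end{cases}
\]
Free waves tend weakly to zero, so $U$ is nonradiating and $w(t_n)\rightharpoonup Z(0)$.

Next, Duhamel's formula gives
\begin{equation}\label{eq:twoD}
w(t)=i\int_0^\infty e^{-i\tau\LR{D}}f(u(t+\tau))\,d\tau=e^{it\LR{D}}w(0)-i\int_0^te^{i\tau\LR{D}}f(u(t-\tau))\,d\tau,
\end{equation}
where the first integral converges weakly. Apply $\chi_+\Lambda_\delta$ to the first expression and $\chi_-\Lambda_\delta$ to the second. The term $\chi_-\Lambda_\delta e^{it\LR{D}}w(0)$ tends to zero in $L^2$, by Lemma~\ref{lem:prop} and density. By the same lemma, the integrals over $\tau\ge T$ contribute $O(1/T)$, uniformly in $t$. By \eqref{eq:source}, the integrals over $\tau\le T$ are bounded in $H^1$ and in $\LR{x}^{-2}L^2$, and so are precompact in $L^2$. Hence $P_\delta w(t_n)\to P_\delta Z(0)$ in $L^2$ for every $\delta$. This is the convergence for $\|\cdot\|_*$.

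Let $d=5$ and $P=1-P_\delta$. The kernel of $P^2e^{i\tau\LR{D}}$ is $O(\min(\delta^5,|\tau|^{-5/2}))$, and $f(u)$ is bounded in $L^1$. As in \cite{T2}, we pair the two expressions in \eqref{eq:twoD}. Since $e^{-it\LR{D}}w(t)\rightharpoonup0$, we obtain
\[
\limsup_{t\to\infty}\|Pw(t)\|_{L^2}^2\les\int_0^\infty\!\!\int_0^\infty\min\big(\delta^5,(\tau+\tau')^{-5/2}\big)\,d\tau\,d\tau'\les\delta.
\]
Thus $w(t_n)\to Z(0)$ in $L^2$.
\end{proof}

Theorem~\ref{th:main} now follows from Theorem~\ref{th:rigid}. Let $\Omega$ be the set of limit points of the continuous curve $\vec u(t)-\vec u_L(t)$ as $t\to\infty$. By Proposition~\ref{prop:seq}, this set is bounded, compact and connected, and it attracts the curve. By Theorem~\ref{th:rigid}, it is contained in $\calS$. Moreover $\vec u_L(t_n)\rightharpoonup0$, and the compactness of the radial Sobolev embedding gives
\begin{equation}\label{eq:potential}
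\int F(u(t_n))\,dx\to\int F(U(0))\,dx.
\end{equation}
For $d=5$, expanding the quadratic parts of $E$ and $Q$ therefore gives the energy and the charge of $U$.

\subsection{Rigidity}\label{sec:rigid}

Let $U$ be nonradiating. We use the null coordinates $a=x-t$ and $b=x+t$ on $\R^2$, and denote derivatives by subscripts. For $x\neq0$ the equation is
\begin{equation}\label{eq:null}
4U_{ab}=U-f(U)-\frac{d-1}xU_x.
\end{equation}
By \eqref{eq:radial}, $U\to0$ as $|x|\to\infty$, uniformly in $t$.

For $u\in\C^N$, let $q(u)$ be the Hermitian matrix $uu^*$. It determines $u$ up to a phase, and the kernel of $dq(u)$ is $\R Ju$ when $u\ne0$. The linear functions of $q(u)$ are the \emph{Hermitian forms} $g(u)=Au\cdot u$. As $g$ varies, the gradient $\nabla g(u)=2Au$ at a point $u\neq0$ takes all values orthogonal to $Ju$.

We also write $q$ for the map $q\circ U$ on $\R^2$. A point has \emph{rank two} if $q_a$ and $q_b$ are linearly independent there. This implies $x\ne0$ and $q\ne0$. A \emph{partner} of a point $p$ is a point $p'\ne p$ with $a(p')=a(p)$ and $q(p')=q(p)$.

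\begin{proposition}\label{prop:partner}
For generic $F\in\calF$ and every nonradiating solution, each point of rank two has a partner.
\end{proposition}

A \emph{coincidence} is a smooth map $T(a,b)=(a+\tau,S(a,b))$, with $\tau\in\mathbb Q$, defined on an open set $V$, such that $q\circ T=q$ and such that $x$, $q_a$, $q_b$ do not vanish on $V\cup T(V)$. We write $\odot$ for the symmetric tensor product.

\begin{proposition}\label{prop:coinc}
For generic $F\in\calF$ and every nonradiating solution, the following statements hold.
\begin{enumerate}
\item[(i)] For any coincidence $T$ and any $p\in V$, we have $(q_a\odot q_b)(p)=(q_a\odot q_b)(Tp)$.
\item[(ii)] If a coincidence is a translation which changes $x$, then $q_x=0$ on $V$.
\item[(iii)] There is no nonempty open set on which $x$, $q_a$, $q_b$ do not vanish and $U_b\in\operatorname{span}(U,JU)$.
\end{enumerate}
\end{proposition}

Both propositions are proved in Section~\ref{sec:generic}.

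\begin{proof}[Proof of Theorem~\ref{th:rigid}]
Let $F$ satisfy the conclusions of both propositions, and let $U\not\equiv0$ be nonradiating.

\smallskip
\textbf{Step 1: there is no point of rank two.} Otherwise there are a small open set $V_0$, on which $|q|$ is bounded below, and a linear map $\pi$ into $\R^2$ such that $\pi q$ is a diffeomorphism on $V_0$. Since $q\to0$ as $|x|\to\infty$, all partners of points of $V_0$ lie in a compact set $\mathcal K$.

By Sard's theorem, there is $p_0\in V_0$ such that $\pi q(p_0)$ is a regular value of $\pi q$. It has finitely many preimages in $\mathcal K$. So there are local diffeomorphisms $T_1,\dots,T_m$, defined near $p_0$ and without fixed points, such that $\pi q\circ T_j=\pi q$ and every partner of a point $p$ near $p_0$ is one of the $T_jp$. By Proposition~\ref{prop:partner}, the closed sets $\{p:\ T_jp\text{ is a partner of }p\}$ cover a neighborhood of $p_0$. One of them contains a disk $V$. On $V$ we obtain a coincidence $T(a,b)=(a,S(a,b))$ without fixed points, with rank two on both $V$ and $T(V)$.

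Denote by a prime the evaluation at $Tp$. The chain rule gives $q_a=q_a'+S_aq_b'$ and $q_b=S_bq_b'$. By Proposition~\ref{prop:coinc}(i),
\[
S_b\,q_a'\odot q_b'+S_aS_b\,q_b'\odot q_b'=q_a'\odot q_b'.
\]
Hence $S_b=1$ and $S_a=0$. Thus $T$ is a nonzero translation in $b$, and it changes $x$. By (ii), $q_x=0$ on $V$, which contradicts rank two.

\smallskip
\textbf{Step 2: local structure.} Put
\[
\rho=|U|^2,\qquad [\alpha,\beta]=\alpha_t\beta_t-\alpha_x\beta_x,\qquad n=[\rho,\rho]=-4\rho_a\rho_b,\qquad \Box=\p_t^2-\p_x^2-\tfrac{d-1}x\p_x.
\]
We work near a point where $x\ne0$ and $n\ne0$. By Step 1, $q$ is locally a function of $\rho$. For small rational $\tau$, the condition $\rho(a+\tau,S)=\rho(a,b)$ therefore defines a coincidence. Taking the trace in both factors in (i), we find that $n$ has the same value at $p$ and $Tp$. By continuity, $n$ is locally a function of $\rho$.

Write $U=e^{\theta J}\Gamma(\rho)$, with $\theta$ and $\Gamma$ smooth. The equation becomes
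\begin{equation}\label{eq:Gamma}
n\,\Gamma''+(\Box\rho)\,\Gamma'+2[\rho,\theta]\,J\Gamma'+(\Box\theta)\,J\Gamma-[\theta,\theta]\,\Gamma=f(\Gamma)-\Gamma.
\end{equation}
By (iii), the four vectors $\Gamma'$, $J\Gamma'$, $J\Gamma$, $\Gamma$ are linearly independent for a dense set of values of $\rho$. Consequently
\begin{equation}\label{eq:iso}
\Box\rho,\quad[\rho,\theta]\quad\text{and}\quad[\theta,\theta]\quad\text{are locally functions of }\rho.
\end{equation}

Suppose that $n<0$. As in the classical study of isoparametric functions, we deduce that the level curves of $\rho$ have constant curvature. Choose a function $y$ of $\rho$ with $[y,y]=-1$ and $y_x>0$, and write $y_x=\cosh\beta$, $y_t=-\sinh\beta$. The vector field $\nu=\sinh\beta\,\p_t+\cosh\beta\,\p_x$ satisfies $\nu y=1$ and $\nu\beta=0$. Set
\[
\kappa=\cosh\beta\,\beta_t+\sinh\beta\,\beta_x,\qquad\mu=x^{-1}\cosh\beta.
\]
Thus $\kappa$ is the derivative of the rapidity $\beta$ with respect to proper time along the level curves. A direct computation gives $\nu\kappa=-\kappa^2$ and $\nu\mu=-\mu^2$. By \eqref{eq:iso}, $-\Box y=\kappa+(d-1)\mu$ is a function of $y$. Applying $\nu$, we see that $\kappa^2+(d-1)\mu^2$ is a function of $y$ as well. These two quantities leave at most two possible values for $\kappa$. Hence $\kappa$ is locally constant on level curves.

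\smallskip
\textbf{Step 3: $\rho$ is independent of $t$.} Suppose that $\rho_t\not\equiv0$. We claim that $n\ne0$ at some point where $\rho_t\ne0$. If not, there is a point where, say, $\rho_a=0\ne\rho_b$, and $\rho_a$ vanishes identically near every such point. Then $\rho$ and $\rho_b$ are constant along a whole line $b=\text{const}$. The decay of $U$ gives $\rho=0$ on this line, which is incompatible with $\rho\ge0$ and $\rho_b\ne0$.

We may thus choose a point $p$ with $x\,n\,\rho_t\ne0$ at which $\rho$ takes a positive regular value. Let $\gamma$ be the component of the level set through $p$. It is a properly embedded curve on which $x$ is bounded. By Step 2, $n$ is constant on $\gamma$. This remains true across $x=0$, since there $n=\rho_t^2$, so that $\gamma$ is transverse to the axis.

If $n>0$, then $\gamma$ is a spacelike graph over all $x\in\R$, which is impossible. So $n<0$, the curve avoids $x=0$, and it is a timelike graph over all $t\in\R$ with constant $\kappa$. It is therefore a hyperbola or a straight line. Since $x$ is bounded on it, it is a line $x=\text{const}$. This contradicts $\rho_t(p)\ne0$.

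\smallskip
\textbf{Step 4: conclusion.} Choose an interval $I\subset(0,\infty)$ on which $\rho_x\ne0$. By Step 1, $q_t=0$ on the strip $\R\times I$, so $U=e^{\theta J}\Gamma(\rho(x))$ on the whole strip. By \eqref{eq:iso}, $\theta_x$ and $\theta_t^2$ depend only on $x$. So does $\theta_t$, by continuity, and then $\theta_{tx}=0$ shows that $\theta_t=\omega$ is constant.

Hence, for every $t_0$, the solutions $U(t+t_0,x)$ and $e^{\omega t_0J}U(t,x)$ agree on the strip. On $x>0$, equation \eqref{eq:null} is a semilinear wave equation in which $x$ can serve as the time variable. By uniqueness for its Cauchy problem, the two solutions agree everywhere. Thus $U$ is a solitary wave.
\end{proof}

\section{Generic properties of nonradiating solutions}\label{sec:generic}

\subsection{Oscillating perturbations}

Let $g$ be a real polynomial in $q(u)$, and let $\chi\in C_c^\infty(\C^N\setminus\{0\})$ be invariant. For an integer $s\ge6$ and large $\lambda$, set
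\[
h_\lambda=\lambda^{-s-1}\chi\cos(\lambda g).
\]
Then $h_\lambda\in\calE$, $h_\lambda\to0$ in $C^s$, and
\begin{equation}\label{eq:gradh}
\nabla h_\lambda=-\lambda^{-s}\chi\sin(\lambda g)\nabla g+\lambda^{-s-1}\cos(\lambda g)\nabla\chi
\end{equation}
is bounded in $C^s$.

We call a closed set $\calC\subset\calZ_K$ \emph{fragile} if there are $g$ and $\chi$ with the following property: for every $F_0\in\calF$ and every $s\ge6$, the set $\calC$ contains no pair $(F_0+h_\lambda,U)$ once $\lambda$ is large enough. Any neighborhood of $F_0$ contains $F_0+h_\lambda$ when $s$ and then $\lambda$ are large. By Lemma~\ref{lem:proper}, the projection of a fragile set to $\calF$ is therefore closed and nowhere dense. So, to prove that a property is generic, it suffices to cover the pairs $(F,U)$ which violate it by countably many fragile sets.

To prove fragility we argue by contradiction. We suppose that $(F_0+h_\lambda,U)\in\calC$ for a sequence $\lambda\to\infty$, where $U$ depends on $\lambda$, and we write $G=g(U)$. All bounds below are uniform in $\lambda$. By Lemma~\ref{lem:reg}, the equation, and the one-dimensional Sobolev inequality, on compact subsets of $\{x\ne0\}$ we have
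\begin{equation}\label{eq:bounds}
\|\p^\alpha U\|_{L^\infty}\les1\quad(|\alpha|\le s),\qquad\|\p^\alpha U\|_{L^2}\les1\quad(|\alpha|=s+1).
\end{equation}
Equation \eqref{eq:null} then gives
\begin{equation}\label{eq:mixed}
\|\p^\alpha U_{ab}\|_{L^2}\les1\qquad(|\alpha|\le s).
\end{equation}

\subsection{Emission along a light ray: proof of Proposition \ref{prop:partner}}

Let $p$ be a point of rank two without a partner. Choose a linear form $\ell$ with $\ell(q_b)=0\ne\ell(q_a)$ at $p$, and let $g=\ell(q)+C|q-q(p)|^2$ with $C$ large. Then $G_b=0$, $G_a\ne0$ and $G_{bb}\ne0$ at $p$. Since $p$ has no partner and $q\to0$ at infinity, the null lines near $p$ take values close to $q(p)$ only near $p$. Take $\chi$ supported near the orbit of $U(p)$ and equal to $1$ closer to it. Then there are an integer $M$ and compact intervals $A$, $B$, with $|x|\ge1/M$ on $A\times B$, such that:
\begin{enumerate}
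\item[(a)] $|G_a|\ge1/M$ and $|G_{bb}|\ge1/M$ on $A\times B$;
\item[(b)] for each $a\in A$, there is $b(a)\in B$ such that $G_b=0$ and $\chi(U)=1$ at $(a,b(a))$;
\item[(c)] $\chi(U)=0$ at $(a,b)$ whenever $a\in A$ and $b\notin B$.
\end{enumerate}
By the implicit function theorem, we may take the coefficients of $g$ and the endpoints of $A$ and $B$ rational, and $\chi$ in a fixed countable family. Conditions (a)--(c) define a closed subset $\calC$ of $\calZ_K$, and it remains to show that $\calC$ is fragile.

Let $(F_0+h_\lambda,U)\in\calC$. Fix $\vartheta\in C_c^\infty(\operatorname{int}A)$ equal to $1$ on an interval $A'$. We estimate the real vector valued function
\[
I(a)=\int_B|x|^{\frac{d-1}2}\nabla h_\lambda(U(a,b))\,db
\]
from above and from below.

\smallskip
\textbf{Step 1: $\|\vartheta I\|_{H^{s+1}}\les1$.} Put $n_0=\nabla F_0(U)$ and $n_1=\nabla h_\lambda(U)$, regarded as radial functions on $\R^d$, and let $\Lambda=\Lambda_1$. Since $U$ is nonradiating,
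\[
\int_\R\vartheta\,e^{-it\LR{D}}\Lambda\big(n_0(t)+n_1(t)\big)\,dt=0.
\]
By Lemmas~\ref{lem:prop} and~\ref{lem:reg}, the contribution of $n_0$ is bounded in $H^{s+1}$. The function $n_1$ is bounded in $H^s$ and supported in a fixed ball. By the last assertion of Lemma~\ref{lem:prop}, its contribution over $|t|\ge T$ is bounded in $H^{s+1}$, for a fixed large $T$. For $|t|\le T$, the operator $e^{-it\LR{D}}$ differs from the translation $e^{itD}$, at frequencies $\xi\le-\frac12$, by an operator of order $-1$. Hence
\begin{equation}\label{eq:ray}
\vartheta(a)\int_{-T}^T(\Lambda n_1)(t,a+t)\,dt\quad\text{is bounded in }H^{s+1}.
\end{equation}

We now read two facts off \eqref{eq:Abel}. First, if $\psi$ is supported in a fixed ball and vanishes near the radius $|x_0|$, then $\Lambda\psi$ is smooth near $x_0$, with all derivatives bounded in terms of $\|\psi\|_{L^2}$. Second, near a point $x_0\ne0$, the operator $\calR$ is a fractional integral of order $\frac{d-1}2$ with a smooth amplitude. So $\Lambda$ acts there on $\psi(|x|)$ as a pseudodifferential operator of order zero with principal symbol $c\,|x|^{(d-1)/2}\zeta(-\xi)$, where $c\ne0$ depends only on the sign of $x_0$.

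By (c) and the first fact, only the part of $n_1$ located in $A\times B$ matters in \eqref{eq:ray}. The sign of $x$ is constant on that set. By the second fact, and since $n_1$ is bounded in $H^s$, we conclude that $\zeta(-D)(\vartheta I)$ is bounded in $H^{s+1}$. As $I$ is real, the same is true of $\zeta(D)(\vartheta I)$, and Step 1 follows.

\smallskip
\textbf{Step 2: $\|\p_a^{s+1}I\|_{L^2(A')}\gtrsim\lambda^{1/2}$.} By \eqref{eq:gradh} and \eqref{eq:bounds},
\[
\p_a^{s+1}I=-\lambda\int_B|x|^{\frac{d-1}2}\chi(U)\,G_a^{s+1}\,\nabla g(U)\,\sin^{(s+1)}(\lambda G)\,db+O_{L^2}(1).
\]
The phase $G(a,\cdot)$ has a single, uniformly nondegenerate critical point $b(a)$. The amplitude is supported in $B$, and both phase and amplitude are bounded in $C^{s-1}$. Stationary phase gives
\[
\p_a^{s+1}I=\lambda^{1/2}\,v(a)\sin\big(\lambda m(a)+c'\big)+O_{L^2}(1),\qquad m(a)=G(a,b(a)),
\]
with a constant $c'$. We have $|v(a)|\gtrsim1$ by (a) and (b), because $|\nabla g(U)|\ge|G_a|/|U_a|$. Also $m'=G_a$ is bounded above and away from zero. This proves Step 2.

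The two steps are incompatible for large $\lambda$, so $\calC$ is fragile.\qed

\subsection{Forced oscillations: proof of Proposition \ref{prop:coinc}}

Fix a Hermitian form $g$ and a number $\tau$, and let $G=g(U)$. A \emph{pair of sheets} consists of two smooth maps $p_1(a,y)$, $p_2(a,y)$ from a rectangle into $\R^2$ such that
\[
a(p_1)=a,\qquad a(p_2)=a+\tau,\qquad G(p_1)=G(p_2)=y,\qquad xG_aG_b\ne0\ \text{ at $p_1$ and $p_2$}.
\]
On each sheet, the coordinate vector fields of $(a,y)$ are
\begin{equation}\label{eq:fields}
\p_y=G_b^{-1}\p_b,\qquad Y=\p_a-G_aG_b^{-1}\p_b.
\end{equation}
A \emph{jet function of order $k$} is a smooth function of $(a,y)$, of $p_1$, $p_2$, and of the derivatives of $U$ of order at most $k$ at $p_1$ and $p_2$. It is defined wherever $xG_aG_b\ne0$ at both points. If $W$ is a jet function of order two, let $\delta W$ be its derivative in the direction which changes only the second derivatives of $U$, by
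\begin{equation}\label{eq:delta}
\delta U_{\mu\nu}=\frac{G_\mu G_\nu}{G_aG_b}\,\nabla g(U),\qquad\mu,\nu\in\{a,b\},
\end{equation}
simultaneously at $p_1$ and at $p_2$.

\begin{lemma}\label{lem:response}
Fix $g$, $\tau$ and a jet function $W$ of order two. For generic $F\in\calF$ and every nonradiating solution, if $W$ vanishes identically on a pair of sheets, then so does $\delta W$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails for $(F,U)$. After shrinking the sheets, we find an integer $M$, a sign $\pm$, and compact intervals $A$, $A_1$, $B_1$, $B_2$ with rational endpoints, such that:
\begin{enumerate}
\item[(a)] $|x|,|G_a|,|G_b|,|U|\ge1/M$ and $|U|\le M$ on $A\times B_1$ and on $(A+\tau)\times B_2$;
\item[(b)] $G(a,B_1)$ and $G(a+\tau,B_2)$ contain $A_1$ for each $a\in A$;
\item[(c)] $W=0$ and $\pm\delta W\ge1/M$ on the pair of sheets over $A\times A_1$ determined by (a) and (b).
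\end{enumerate}
These conditions define countably many closed sets $\calC\subset\calZ_K$. We show that each of them is fragile, using $g$ and a cut-off $\chi$ equal to $1$ near $\{1/M\le|u|\le M\}$.

Let $(F_0+h_\lambda,U)\in\calC$, and fix a nonzero function $\vartheta\ge0$ in $C_c^\infty(\operatorname{int}(A\times A_1))$. For functions of $(a,y)$, write $X\equiv X'$ if
\[
\iint(X-X')e^{i\lambda y}\,da\,dy=O(\lambda^{-1}).
\]
In the following three rules, $c$ is a jet function, independent of $\lambda$, with compact support in the interior of $A\times A_1$. Derivatives of $U$ are evaluated on either sheet.

\smallskip
\emph{Rule 1. If $c$ has order at most $s$, then $c\equiv0$.} This follows from one integration by parts in $y$ and \eqref{eq:bounds}.

\smallskip
\emph{Rule 2. If $c$ has order at most $3$ and $|\alpha|=s+1$, then $c\,\p^\alpha U\equiv0$.} If $\p^\alpha$ contains $\p_a$, we integrate by parts with the field $G_b^{-1}\p_b$ of the sheet in question. Otherwise we use $G_a^{-1}\p_a$. Both fields map $e^{i\lambda y}$ to $i\lambda e^{i\lambda y}$. When the derivative falls on $\p^\alpha U$, it produces a derivative of $U_{ab}$ of order $s$, which is controlled by \eqref{eq:mixed}. The other terms are controlled by \eqref{eq:bounds}.

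\smallskip
\emph{Rule 3. If $c$ has order at most $2$ and $|\alpha|=s+1$, then $c\,\p_a\p^\alpha U\equiv c\,G_aG_b^{-1}\p_b\p^\alpha U$.} By \eqref{eq:fields}, the difference is $c\,Y\p^\alpha U$. Since $Ye^{i\lambda y}=0$, integration by parts replaces it by $-(Yc)\p^\alpha U$, to which Rule 2 applies.

\smallskip
Now expand the identity $\p_y^s(\vartheta W)=0$ by the chain rule. The terms containing derivatives of $U$ of order $s+2$ are displayed below. Derivatives of order $s+1$ occur linearly, with coefficients of order at most $3$, and the remaining terms have order at most $s$. By Rules 1 and 2, and then by Rule 3,
\[
0\equiv\vartheta\sum\frac{\p W}{\p U_{\mu\nu}}\cdot G_b^{-s}\,\p_b^sU_{\mu\nu}
\equiv\vartheta\sum\frac{\p W}{\p U_{\mu\nu}}\cdot\frac{G_\mu G_\nu}{G_aG_b}\,G_b^{-s}\,\p_b^sU_{ab}.
\]
The sums run over both sheets and over $\mu\nu\in\{aa,ab,bb\}$.

We compute $\p_b^sU_{ab}$ from \eqref{eq:null} with $f=\nabla F_0+\nabla h_\lambda$. All terms except the one containing $\nabla h_\lambda$ are covered by Rules 1 and 2. By \eqref{eq:gradh} and \eqref{eq:bounds}, on both sheets
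\[
-\p_b^s\big(\nabla h_\lambda(U)\big)=G_b^s\,\sin^{(s)}(\lambda y)\,\nabla g(U)+O(\lambda^{-1}).
\]
Therefore $\vartheta\,\delta W\sin^{(s)}(\lambda y)\equiv0$. The function $\sin^{(s)}(\lambda y)e^{i\lambda y}$ is the sum of a constant of modulus $\frac12$ and a multiple of $e^{2i\lambda y}$. The latter contributes $O(\lambda^{-1})$, after an integration by parts. Hence
\[
\iint\vartheta\,\delta W\,da\,dy=O(\lambda^{-1}),
\]
which contradicts (c) for large $\lambda$.
\end{proof}

We apply the lemma to countably many triples $(g,\tau,W)$, where $\tau$ and the Hermitian forms involved are rational. Let $T$ be a coincidence and $p\in V$. For an open dense set of forms $g$, we have $G_aG_b\ne0$ at $p$ and $Tp$. Near $p$ we then have a pair of sheets with $p_2=Tp_1$, on which $q(p_1)=q(p_2)$.

\begin{proof}[Proof of (i)]
Let $k$ be a second Hermitian form, and take
\[
W=\p_y^2\,k(U(p_1))-\p_y^2\,k(U(p_2)),
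\]
which vanishes identically. On each sheet, $\p_y^2k=G_b^{-2}(k_{bb}-k_yG_{bb})$, where $k$ stands for $k(U)$. By \eqref{eq:delta},
\[
\delta(\p_y^2k)=\frac{\sigma}{G_aG_b},\qquad \sigma=(\nabla k-k_y\nabla g)\cdot\nabla g=\nabla k\cdot\big(\nabla g-|\nabla g|^2\p_yU\big).
\]
The quantity $\sigma$ is the same on both sheets, since $\nabla k\cdot\nabla g$ and $|\nabla g|^2$ are invariant functions and $k_y$ is the same.

The orthogonal complement of $JU$ has dimension $2N-1\ge2$. So, for an open dense set of forms $g$, the vector $\nabla g$ is not parallel to the projection of $U_b$ on this space at $p$. For such $g$ we can choose a rational $k$ with $\sigma(p)\ne0$. Then $\delta W=0$ gives $(G_aG_b)(p)=(G_aG_b)(Tp)$. By density, this holds for all linear functions $g$ of $q$, which is (i).
\end{proof}

\begin{proof}[Proof of (ii)]
By \eqref{eq:null},
\[
4G_{ab}=4D^2g(U_a,U_b)+\nabla g(U)\cdot(U-f(U))-\frac{d-1}xG_x.
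\]
The second term on the right is an invariant function of $U$. Since $T$ is a translation, $G$ and its derivatives agree on the two sheets. Subtracting the two equations, we find that
\[
W_0=4D^2g(U_a,U_b)(p_1)-4D^2g(U_a,U_b)(p_2)-\varkappa\,G_x(p_1),\qquad\varkappa=\frac{d-1}{x(p_1)}-\frac{d-1}{x(p_2)},
\]
vanishes identically. Take $W=\p_yW_0$. By \eqref{eq:delta}, $G_aG_b\,\delta W$ is the derivative of $W_0$ in the direction which changes $U_\mu$ by $G_\mu\nabla g$. In this direction, the derivative of $D^2g(U_a,U_b)$ is
\[
\tfrac12(G_a\p_b+G_b\p_a)|\nabla g(U)|^2,
\]
which is the same on both sheets. Hence
\[
0=G_aG_b\,\delta W=-\varkappa\,G_x|\nabla g|^2.
\]
Since $\varkappa\ne0$, we get $G_x(p)=0$ for a dense set of forms $g$. Thus $q_x(p)=0$.
\end{proof}

\begin{proof}[Proof of (iii)]
Suppose that such an open set exists, and take for $T$ the identity. Let $\Pi$ be the orthogonal projection onto the complement of $\operatorname{span}(U,JU)$. The components of $W=\p_y(\Pi U_b)$ vanish identically, while
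\[
\delta W=G_a^{-1}\,\Pi\nabla g(U).
\]
Since $N\ge2$, this is nonzero at a given point for an open dense set of forms $g$, which contradicts Lemma~\ref{lem:response}.
\end{proof}

This completes the proof of Proposition~\ref{prop:coinc}, and with it the proofs of Theorems~\ref{th:rigid} and~\ref{th:main}.

\appendix
\section{Boundedness of global solutions}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{th:special}]
For small $h$ we have $F(u)\le\frac38|u|^2$, so that $\|\vec u\|_{\calH}^2\le8E$. Thus all solutions are global and bounded, and Theorem~\ref{th:main} applies.

Since $|Q|\le\frac12(\|u\|_{L^2}^2+\|\p_tu\|_{L^2}^2)$, we have $\int F(u(t))\,dx\ge|Q|-E$ for all $t$. If $E<|Q|$, then \eqref{eq:potential} shows that $0\notin\Omega$. There is no nonzero solitary wave with $\omega=0$, by the Pohozaev identity
\[
\frac{d-2}2\int|\nabla\varphi|^2\,dx+d\int\Big(\frac12|\varphi|^2-F(\varphi)\Big)dx=0.
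\]
Finally, $F(u_*)>0$ for some $u_*$. Let $\varphi$ be equal to $u_*$ on a large ball and cut off over a shell of unit width. The data $(\varphi,J\varphi)$ then satisfy $E-|Q|=\int\big(\frac12|\nabla\varphi|^2-F(\varphi)\big)dx<0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
It suffices to show that a solution defined for all $t\ge0$ is bounded. We repeat the argument of Cazenave \cite{Caz}. For small $h$ we have $u\cdot f(u)\ge3F(u)$. Hence $y=\|u\|_{L^2}^2$ satisfies
\begin{equation}\label{eq:convex}
y''\ge5\|\p_tu\|_{L^2}^2+\|u\|_{H^1}^2-6E.
\end{equation}
If $y>6E$ and $y'>0$ at some time, both inequalities persist, and $yy''\ge\frac54(y')^2$. Then $y^{-1/4}$ is positive, concave and strictly decreasing on a half-line, which is impossible. So $y\le\max(y(0),6E)$.

Integrating \eqref{eq:convex} against translates of a fixed nonnegative bump function, we see that $e(t)=\|\vec u(t)\|_{\calH}^2$ has bounded integrals over unit intervals. On the other hand, $e'=2\int f(u)\cdot\p_tu\,dx\les e^2$ by the Sobolev inequality. Gronwall's lemma on intervals of length at most two now shows that $e$ is bounded.
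\end{proof}

\end{document}
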